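\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{defn}[equation]{Definition}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ev}{\operatorname{ev}}
\numberwithin{equation}{section}

\begin{document}
\title{Patching along Conics and Forms over $p$-adic Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove a theorem of Ax--Kochen type for function fields of $p$-adic curves. If $p$ exceeds a bound depending only on $d$, then every nonsingular form of degree $d$ in more than $d^2(d^2+1)/2$ variables over such a field has a nontrivial zero. A similar assertion holds for smooth complete intersections. The proof uses a form of patching in which families of conics take the place of a group action.
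\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This paper applies patching over fields \cite{HH} to forms of arbitrary degree. Our main result (Theorem~\ref{main}) has the following special case.

\medskip

\noindent{\it For every $d\ge 2$ there is a number $p_0(d)$ with this property: if $p>p_0(d)$ and $F$ is the function field of a curve over a finite extension of $\Q_p$, then every nonsingular form of degree $d$ in more than $d^2(d^2+1)/2$ variables over $F$ has a nontrivial zero in $F$.}

\medskip

\noindent The bound on $p$ does not depend on the ground field, on the curve, or on the coefficients of the form.

The model for this statement is the theorem of Ax and Kochen \cite{AK}, by which $d^2+1$ variables suffice over $\Q_p$ once $p$ is large in terms of $d$. Their theorem does not pass directly to $\Q_p(x)$. The method of Tsen and Lang (\cite{tsen}, \cite{lang}) turns a form over $\Q_p(x)$ into a system of forms over $\Q_p$, but the size of the system grows with the degrees of the coefficients, and so the resulting bound on $p$ depends on the form. For $d=2$ it is known that nine variables suffice. This was shown for odd $p$ by Parimala and Suresh \cite{PS}, then through patching by Harbater, Hartmann and Krashen \cite{HHK09}, and for all $p$ by Leep \cite{leep}, using work of Heath-Brown on systems of quadratic forms. The difficulty in extending the last approach, even to $d=3$, is discussed in \cite{HB}. Reduction to diagonal forms in the manner of Brauer leads to bounds that are doubly exponential in $d$ (see \cite{wooley}). We know of no earlier bound over $\Q_p(x)$ that is polynomial in $d$.

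Patching applies to a quadric because the orthogonal group acts transitively on it, so that local points can be matched by factoring a matrix. A hypersurface of higher degree has no such group. Instead we join two local points by a conic defined over an annulus. We then let the parameter on the conic be a monomial $cx^N$ that is very small on one boundary circle and very large on the other. The remaining errors are removed by deforming the conic. The existence of the conic is a problem of bounded size over a henselian field, and to that problem the Ax--Kochen--Ershov principle does apply.

Several ingredients have earlier sources. The reduction to the line and the method of successive approximation come from \cite{HH}. Patching along circles of irrational radius is due to Mehmeti \cite{meh}. Rational curves and implicit functions were used in patching for reductive groups and their flag varieties by Gille and Parimala \cite{GP}. Our gluing step is an analytic relative of the smoothing of trees of free curves (\cite{kol96}, \cite{kol99}); for Runge approximation by rational curves in the complex setting, see \cite{DGX}. Chains of lines on complete intersections of low degree are a standard device (e.g.\ \cite{dJS}, \cite{pir}).

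In two respects we fall short of the natural conjecture, that $d^3+1$ variables suffice for every form when $p$ is large. Our bound has order $d^4$ rather than $d^3$ (see Remark~\ref{lower}). Also, singular forms are covered only if the singular locus has large codimension (Corollary~\ref{singular}).

Section~\ref{setup} states the two local conditions on which the method rests, and Section~\ref{prelim} collects the analytic preliminaries. Points are patched over the line in Section~\ref{line}, and over general curves in Section~\ref{curves}. Section~\ref{applications} verifies the local conditions for complete intersections and deduces the main theorem. (A reader willing to accept Theorem~\ref{curvepatching} can pass directly from Section~\ref{setup} to Section~\ref{applications}.)

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The setup for patching points}\label{setup}
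%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{notation}\label{basic}
Let $T$ be a complete discrete valuation ring with uniformizer $t$, residue field $k$, and fraction field $K$ of characteristic zero. Fix a $t$-adic absolute value $|\cdot|$ on $K$. Let $F$ be a function field in one variable over $K$, in which $K$ is algebraically closed. Let $\mathcal V$ be the set of rank one valuations of $F$ whose valuation ring contains $T$, and write $F_v$ for the completion at $v\in\mathcal V$. An {\bf overlap field} is an extension $H$ of $F$ that is henselian for a valuation whose residue field is finite over $k$ and whose value group has rational rank two.
\end{notation}

The following relation replaces that of lying in the same orbit of a group.

\begin{defn}\label{linkdef}
Let $Z$ be a smooth variety over a field $L$. Two points $z_1,z_2\in Z(L)$ are {\bf linked} if there exist a smooth $L$-variety $M$, a morphism $\Psi:M\times\P^1\to Z$, and a point $m\in M(L)$, such that the map
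$$\ev=\bigl(\Psi(\,\cdot\,,0),\Psi(\,\cdot\,,\infty)\bigr):M\to Z\times Z$$
takes $m$ to $(z_1,z_2)$ and is smooth at $m$.
\end{defn}

This relation is symmetric, and it is compatible with Weil restriction:

\begin{lemma}\label{weil}
Let $L_1,\dots,L_q$ be finite separable extensions of a field $L$, and let $Z_j$ be a smooth quasi-projective $L_j$-variety. Let $W=\prod_j\Res_{L_j/L}Z_j$. Two points of $W(L)=\prod_jZ_j(L_j)$ are linked if their components are linked for every $j$.
\end{lemma}

\begin{proof}
Choose $(M_j,\Psi_j,m_j)$ as in Definition~\ref{linkdef}, with $M_j$ affine, and put $M=\prod_j\Res_{L_j/L}M_j$. Define $\Psi$ by restricting $\prod_j\Res_{L_j/L}\Psi_j$ along the natural map $\P^1_L\to\prod_j\Res_{L_j/L}\P^1_{L_j}$. Over an algebraic closure of $L$, the resulting map $\ev$ is a product of conjugates of the maps $\ev_j$. So it is smooth at $(m_j)_j$.
\end{proof}

Let $Z$ be a smooth projective geometrically integral $F$-variety. Theorem~\ref{curvepatching} will show that $Z$ has an $F$-point, provided that the next two conditions hold:
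\begin{itemize}
\item[] {\it Solvability}: $Z(F_v)\neq\varnothing$ for every $v\in\mathcal V$.
\item[] {\it Linking}: There is a dense open subset $\Omega\subseteq Z\times Z$ such that, for every overlap field $H$ and every $(z_1,z_2)\in\Omega(H)$, the points $z_1,z_2$ are linked over $H$.
\end{itemize}
Both conditions concern henselian fields only. This is the source of the uniformity in the main theorem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary results}\label{prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Functions on discs and annuli}

\begin{notation}\label{rings}
For a series $g=\sum_{n\in\Z}g_nx^n$ over $K$ and a real number $\rho>0$, let $|g|_\rho=\sup_n|g_n|\rho^n$. For $0<r\le s<\infty$, let $A[r,s]$ be the ring of those series for which $|g_n|r^n$ and $|g_n|s^n$ tend to $0$ as $|n|\to\infty$. Its norm is $\|g\|=\max(|g|_r,|g|_s)$. Let $A[0,s]\subset A[s,s]$ consist of the series with no negative powers of $x$, and let $A[r,\infty]\subset A[r,r]$ consist of those with no positive powers, in each case with the induced norm. These rings are Banach $K$-algebras, and they are domains because $|\cdot|_\rho$ is multiplicative. We write $E[r,s]$ for the fraction field of $A[r,s]$; it contains $K(x)$.

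Call $\rho>0$ {\bf irrational} if no positive power of $\rho$ lies in $|K^\times|$. For such $\rho$ we set
$$H_\rho=A[\rho,\rho],\qquad L_\rho=\bigcup_{r<\rho<s}A[r,s]\ \subset\ H_\rho .$$
\end{notation}

By the Weierstrass preparation theorem \cite{lazard}, a nonzero element of $A[r,s]$ is a unit times a polynomial in $x$ (in $x^{-1}$ if $s=\infty$). For $A[0,1]$ the polynomial can be taken monic with coefficients in $T$, and division with remainder by such a polynomial is possible and unique (\cite{BGR}, Section~5.2).

\begin{lemma}\label{henselian}
If $\rho$ is irrational, then $H_\rho$ and $L_\rho$ are fields. With respect to $|\cdot|_\rho$, the field $L_\rho$ is henselian, with residue field $k$ and value group $|K^\times|\rho^{\Z}$.
\end{lemma}

\begin{proof}
The nonzero terms of an element $g\ne0$ of $H_\rho$ have distinct absolute values. Hence $g=cx^n(1+g')$ with $c\in K^\times$ and $|g'|_\rho<1$, and so $g$ is invertible. Suppose that $g\in L_\rho$. Since $|g'|_\sigma$ is continuous in $\sigma$, we have $\|g'\|<1$ in $A[r,s]$ for $r<\rho<s$ close to $\rho$. Thus $g$ is a unit in that ring, and $L_\rho$ is a field. The residue field and the value group can be read off from the same expression for $g$.

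If $|g|_\rho=1$ then $n=0$. It follows that every element of the valuation ring of $L_\rho$ has norm at most $1$ in $A[r,s]$ for $r,s$ close to $\rho$, and that elements of the maximal ideal have norm less than $1$ there. Given a monic polynomial over the valuation ring and a simple root modulo the maximal ideal, Newton's iteration therefore converges in one of the rings $A[r,s]$.
\end{proof}

In particular, $L_\rho$ is also the union of the fields $E[r,s]$ for $r<\rho<s$. The next lemma is the intersection property that we will need.

\begin{lemma}\label{intersection}
Let $r<s$ be irrational, and let $g_1\in E[0,r]$, $g_0\in E[r,s]$ and $g_2\in E[s,\infty]$. Suppose that $g_1=g_0$ in $H_r$ and that $g_0=g_2$ in $H_s$. Then all three are equal to one element of $K(x)$.
\end{lemma}

\begin{proof}
By Weierstrass preparation, there are a nonzero $q\in K[x]$ and an integer $N$ such that $qg_1\in A[0,r]$, $qg_0\in A[r,s]$ and $qg_2\in x^NA[s,\infty]$. These three series have the same coefficients. The first has no terms of negative degree, and the last has no terms of degree greater than $N$. So the common series is a polynomial.
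\end{proof}

\subsection{Implicit functions}

Let $A$ be one of the rings $A[r,s]$, with fraction field $E$. For $Y=(Y_1,\dots,Y_n)$, write $A\langle Y\rangle$ for the Banach algebra of power series over $A$ whose coefficients tend to zero. Let $X$ be a smooth $E$-variety, let $w\in X(E)$, and let $Y$ be a system of \'etale coordinates at $w$ that vanish at $w$. Each $g\in\O_{X,w}$ then has a Taylor series $g(Y)\in E[[Y]]$. The following is a version of Eisenstein's theorem on algebraic power series.

\begin{lemma}\label{eisenstein}
Given finitely many $g\in\O_{X,w}$, there is a nonzero $h\in A$ such that $g(hY)-g(w)\in A\langle Y\rangle$ for each of them.
\end{lemma}

\begin{proof}
By the local structure of \'etale morphisms, $\O_{X,w}$ is the local ring at the origin of a hypersurface $V=\lambda(Y)+Q(Y,V)$ over $E$. Here $\lambda$ is linear, and $Q$ is a polynomial whose terms have degree at least two. Choose a nonzero $h_0\in A$ of norm less than $1$, such that for every coefficient $c$ of $\lambda$ or $Q$, the product $h_0c$ lies in $A$ and has norm less than $1$. On replacing $(Y,V)$ by $(h_0^2Y,h_0V)$, the equation becomes
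$$V=h_0\lambda(Y)+h_0^{-1}Q(h_0^2Y,h_0V).$$
The coefficients on the right lie in $A$ and have norm less than $1$. By the contraction principle, there is a solution $V\in A\langle Y\rangle$ with no constant term. This proves the assertion for $g=V$, with $h=h_0^2$.

Now let $P\in E[Y,V]$ vanish at the origin. The Taylor series of $P$, evaluated at $h_0^2Y$, has no constant term and lies in $c^{-1}A\langle Y\rangle$ for some nonzero $c\in A$. Replacing $Y$ by $t^NcY$ for large $N$ turns it into an element of $A\langle Y\rangle$ of norm less than $1$. Finally, each $g-g(w)$ has the form $P_1/(1+P_2)$ with $P_1,P_2$ of this kind, and one substitution serves for finitely many of them.
\end{proof}

\begin{remark}\label{evaluate}
Suppose that $X$ is affine, and that the functions $g$ include generators of its coordinate ring. The series $g(hY)$ then define a point $\omega(Y)$ of $X$ with $\omega(0)=w$. For $[r',s']\subseteq[r,s]$ and $\xi\in A[r',s']^n$ of norm at most $1$, substitution gives a point $\omega(\xi)\in X(E[r',s'])$, whose \'etale coordinates are $h\xi$. Letting $\xi$ range over $T^n$, we see that $X(E)$ is Zariski dense in the component of $X$ through $w$.
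\end{remark}

\subsection{Overconvergence}

The patches used in \cite{HH} correspond to a closed disc and to the complementary open disc, and these are disjoint. To make them overlap we use the next lemma, which is a simple case of a theorem of Bosch \cite{bosch}.

\begin{lemma}\label{overconvergence}
Let $W$ be a smooth $K(x)$-variety. If $W(E[0,1])\ne\varnothing$, then $W(E[0,s])\ne\varnothing$ for some $s>1$.
\end{lemma}

\begin{proof}
Write $A=A[0,1]$. Near the given point, $W$ is an open subset of a hypersurface $G(U_1,\dots,U_n,V)=0$ on which $G_V=\partial G/\partial V$ does not vanish. By Weierstrass preparation we may rescale the coordinates by a polynomial, so that the point has coordinates $(u,v)\in A^{n+1}$. We may also assume that $G$ has coefficients in $K[x]$. Write $G_V(u,v)=he$, with $h\in T[x]$ monic and $e\in A^\times$.

Divide the coordinates by $h^2$ with remainder, and approximate the quotients by polynomials. This gives $(u',v')\in K[x]^{n+1}$, congruent to $(u,v)$ modulo $h^2A$ and as close to it as we wish. Then $G(u',v')=h^2g$ and $G_V(u',v')=he'$, where $g$ and $e'-e$ are small elements of $A$. By the uniqueness of division, $g$ and $e'$ are polynomials. We have
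$$G(u',v'+h\zeta)=h^2\bigl(g+e'\zeta+\zeta^2R(\zeta)\bigr),\qquad R\in K[x][\zeta],$$
and the maximum $|R|_1$ of the norms of the coefficients of $R$ remains bounded as the approximation improves.

Fix a small $\delta\in(0,1)$. For a close enough approximation, the constant term of $e'$ strictly dominates its other terms at radius $1$, and we have $\delta|R|_1<|e'|_1$ and $|g|_1<\delta|e'|_1$. These are finitely many strict inequalities about polynomials, so they persist at some radius $s>1$. The map $\zeta\mapsto-(g+\zeta^2R(\zeta))/e'$ is then a contraction of the ball of radius $\delta$ in $A[0,s]$. Its fixed point gives a zero $(u',v'+h\zeta)$ of $G$ over $A[0,s]$. For $\delta$ small, this zero is close to $(u,v)$ with respect to $|\cdot|_1$, and so it lies in the given open subset of the hypersurface.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
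\section{The case of the line}\label{line}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now patch two points given on overlapping discs that cover the projective line. Notation~\ref{rings} remains in force.

\begin{thm}\label{linepatching}
Let $W$ be a smooth $K(x)$-variety of pure dimension $n$. Let $0<r_0<\rho<s_0<\infty$, with $\rho$ irrational. Suppose that $w_1\in W(E[0,s_0])$ and $w_2\in W(E[r_0,\infty])$ are linked over $L_\rho$. Then every open subset of $W$ that contains $w_1$ has a $K(x)$-point.
\end{thm}

\begin{proof}
We will construct points over two discs and over an annulus between them, which agree on the two boundary circles.

\medskip

{\it Step 1:} Deforming the points on the discs.

\smallskip

Choose affine open subsets $W_i\subseteq W$ containing $w_i$, with \'etale maps $u_i:W_i\to\A^n$ ($i=1,2$). Take $W_1$ inside the given open subset. Lemma~\ref{eisenstein} and Remark~\ref{evaluate} provide nonzero elements $h_1\in A[0,s_0]$ and $h_2\in A[r_0,\infty]$, together with power series points $\omega_i(Y)$ of $W_i$, such that
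$$\omega_i(0)=w_i,\qquad u_i(\omega_i(Y))=u_i(w_i)+h_iY .$$
These series can be evaluated at arguments of norm at most $1$.

\medskip

{\it Step 2:} Deforming the curve on the annulus.

\smallskip

Let $(M,\Psi,m)$ link $w_1$ and $w_2$ over $L_\rho$. After cutting $M$ by suitable hypersurfaces through $m$ and shrinking it, we may assume that $M$ is affine and that $\ev$ is an \'etale map to $W_1\times W_2$. Then
$$Y=h_1^{-1}\bigl(u_1\circ\Psi(\,\cdot\,,0)-u_1(w_1)\bigr),\qquad
Y'=h_2^{-1}\bigl(u_2\circ\Psi(\,\cdot\,,\infty)-u_2(w_2)\bigr)$$
are \'etale coordinates on $M$ that vanish at $m$. Let $\mu(Y,Y')$ be the corresponding power series point of $M$.

Let $a$ be the coordinate on $\P^1$, and let $b=1/a$. The tuple $h_1^{-1}(u_1\circ\Psi-u_1(w_1))$ is regular at $(m,0)$ and restricts to $Y$ along $a=0$. So it equals $Y+a\Theta_1$, with $\Theta_1$ regular at $(m,0)$. In the same way, $h_2^{-1}(u_2\circ\Psi-u_2(w_2))=Y'+b\Theta_2$, with $\Theta_2$ regular at $(m,\infty)$. We obtain identities of formal power series points:
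\begin{equation}\label{identities}
\begin{aligned}
\Psi(\mu(Y,Y'),a)&=\omega_1\bigl(Y+a\,\Theta_1(Y,Y',a)\bigr),\\
\Psi(\mu(Y,Y'),1/b)&=\omega_2\bigl(Y'+b\,\Theta_2(Y,Y',b)\bigr).
\end{aligned}
\end{equation}
Indeed, in the $i$th identity both sides reduce to $w_i$, and they have the same image under the \'etale map $u_i$.

Choose affine neighborhoods of $(m,0)$ and $(m,\infty)$ in $M\times\P^1$ that map to $W_1$ and $W_2$, and on which $\Theta_1$ and $\Theta_2$ respectively are regular. All of these data are defined over $E[r,s]$ for some $r,s$ with $r_0<r<\rho<s<s_0$. Apply Lemma~\ref{eisenstein} to the components of $\Theta_1,\Theta_2$, and to generators of the coordinate rings of $M$ and of the two neighborhoods. Then shrink $[r,s]$ around $\rho$, with $r$ and $s$ irrational, until the multipliers $h$ supplied by that lemma are units of $A[r,s]$ and the constant terms of the Taylor series lie in $A[r,s]$.

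All of these series now have coefficients in $A[r,s]$, and converge on a closed polydisc of some radius $\varepsilon\in(0,1]$. Let $C\ge1$ bound the Gauss norms of $\Theta_1$ and $\Theta_2$ on that polydisc. Decreasing $\varepsilon$, we may assume that $\varepsilon C\le1$. The identities (\ref{identities}) can then be evaluated at any arguments of absolute value at most $\varepsilon$ in $H_r$ or in $H_s$. On such arguments, $\Theta_i$ is bounded by $C$ and is Lipschitz with constant $C/\varepsilon$.

\medskip

{\it Step 3:} Matching on the two circles.

\smallskip

Choose $\delta>0$ with $\delta C<\varepsilon$. Take $N$ so large that $(s/r)^N\ge\delta^{-2}|t|^{-1}$, and take $c\in K^\times$ with $\delta|t|<|c|r^N\le\delta$. From now on let $a=cx^N$ and $b=1/a$. Thus
$$|a|_r\le\delta,\qquad |b|_s\le\delta .$$

Let $\mathcal B$ be the complete metric space of pairs $(\eta,\eta')$ with
$$\eta\in\bigl(x^{-1}A[r,\infty]\bigr)^n,\quad |\eta|_r\le\varepsilon,\qquad
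\eta'\in\bigl(xA[0,s]\bigr)^n,\quad |\eta'|_s\le\varepsilon,$$
the metric being given by $\max(|\eta|_r,|\eta'|_s)$. Since $|\eta|_s\le|\eta|_r$ and $|\eta'|_r\le|\eta'|_s$, this is the metric induced from $A[r,s]^{2n}$.

For a Laurent series $g$, let $[g]_-$ and $[g]_+$ be the sums of its terms of negative and of positive degree. Define
$$\Phi(\eta,\eta')=\Bigl(-\bigl[a\,\Theta_1(\eta,\eta',a)\bigr]_-\,,\ -\bigl[b\,\Theta_2(\eta,\eta',b)\bigr]_+\Bigr),$$
where the first entry is computed in $H_r^n$ and the second in $H_s^n$. Truncation maps $H_r$ to $x^{-1}A[r,\infty]$ and $H_s$ to $xA[0,s]$ without increasing norms. So $\Phi$ maps $\mathcal B$ to itself, and it is a contraction with constant $\delta C/\varepsilon<1$. Let $(\eta,\eta')$ be its fixed point, and put
$$\xi_1=\eta+a\,\Theta_1(\eta,\eta',a),\qquad \xi_2=\eta'+b\,\Theta_2(\eta,\eta',b).$$
Then $\xi_1$ has no terms of negative degree, and $\xi_2$ has none of positive degree. Hence $\xi_1\in A[0,r]^n$ and $\xi_2\in A[s,\infty]^n$, and both have norm at most $\varepsilon$.

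\medskip

{\it Step 4:} Obtaining a rational point.

\smallskip

Consider the three points
$$\omega_1(\xi_1)\in W_1(E[0,r]),\qquad \Psi(\mu(\eta,\eta'),a)\in W(E[r,s]),\qquad \omega_2(\xi_2)\in W_2(E[s,\infty]).$$
By (\ref{identities}), the first two agree over $H_r$ and the last two agree over $H_s$. In particular, all three lie in $W_1$. Lemma~\ref{intersection}, applied to their coordinates on $W_1$, shows that they come from a point of $W_1(K(x))$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{General curves}\label{curves}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

To pass from the line to the field $F$ of Notation~\ref{basic}, we use the patches of \cite{HH}. Let $\hat X$ be a regular projective $T$-curve with function field $F$ and closed fibre $X$. For a point $P\in X$, not necessarily closed, $F_P$ is the fraction field of the complete local ring of $\hat X$ at $P$. For a non-empty irreducible affine open subset $U\subset X$ that meets only one component, $F_U$ is the fraction field of the $t$-adic completion of the ring of elements of $F$ regular on $U$. Shrinking $U$ enlarges $F_U$. We rely on three known results, in which $Z$ is a smooth $F$-variety.

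\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $Z(F_v)\ne\varnothing$ for all $v\in\mathcal V$, then $\hat X$ can be chosen so that $Z(F_P)\ne\varnothing$ for all $P\in X$ (\cite{HHKP}, Theorem~3.1).
\item If $P$ is a generic point of $X$ and $Z(F_P)\neq\varnothing$, then $Z(F_U)\ne\varnothing$ for some $U$ as above that contains $P$ (\cite{HHK15}, Proposition~5.8).
\item Every finite set of closed points of $X$ is contained in $S=\varphi^{-1}(\infty)$ for some finite $T$-morphism $\varphi:\hat X\to\P^1_T$, where $\infty$ is the point at infinity on the closed fibre. If $S$ contains the points where distinct components of $X$ meet, then
$$F\otimes_{K(x)}E[0,1]=\prod_UF_U,\qquad F\otimes_{K(x)}\operatorname{Frac}T[[x^{-1}]]=\prod_{P\in S}F_P,$$
where $U$ ranges over the components of $X\smallsetminus S$ (\cite{HH}, Proposition~6.6 and Lemma~6.2(a)).
\end{enumerate}

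\begin{thm}\label{curvepatching}
Let $Z$ be a smooth projective geometrically integral $F$-variety that satisfies the solvability and linking conditions of Section~\ref{setup}. Then $Z(F)$ is Zariski dense in $Z$.
\end{thm}

\begin{proof}
Choose $\hat X$ as in (i). By (ii) there is, on each component of $X$, an open set $U$ with $Z(F_U)\ne\varnothing$. Apply (iii) to the finitely many points of $X$ that lie in none of these sets. Let $W=\Res_{F/K(x)}Z$, with respect to the resulting map $\varphi$. This variety is smooth and geometrically integral. By (iii), it has a point over $E[0,1]$ and a point over $\operatorname{Frac}T[[x^{-1}]]$.

By Lemma~\ref{overconvergence}, $W$ has a point over $E[0,s_0]$ for some $s_0>1$. Choose $r_0$ and an irrational $\rho$ with $1<r_0<\rho<s_0$. Since $T[[x^{-1}]]\subset A[r_0,\infty]$, the variety $W$ also has a point over $E[r_0,\infty]$. By Remark~\ref{evaluate}, the points over each of these two fields are Zariski dense.

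Let $Z^\circ\subseteq Z$ be any dense open subset, and let $\Omega$ be as in the linking condition. The Weil restriction of $\Omega\cap(Z^\circ\times Z)$ is a dense open subset of $W\times W$. So we can choose $w_1\in W(E[0,s_0])$ and $w_2\in W(E[r_0,\infty])$ such that the $L_\rho$-point $(w_1,w_2)$ lies in it.

By Lemma~\ref{henselian}, $F\otimes_{K(x)}L_\rho$ is a finite product of overlap fields $H_j$. The pair $(w_1,w_2)$ corresponds to a point of $\Omega(H_j)$ for each $j$. By the linking condition and Lemma~\ref{weil}, the points $w_1$ and $w_2$ are linked over $L_\rho$. Theorem~\ref{linepatching} now gives a $K(x)$-point of $\Res_{F/K(x)}Z^\circ$, that is, an $F$-point of $Z^\circ$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}\label{applications}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We verify the two local conditions for complete intersections. Up to this point, no assumption has been made on the residue field.

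\subsection{Henselian fields}

A field has property $T_i$ if every system of forms over it, of positive degrees $d_1,\dots,d_c$ in more than $\sum_l d_l^i$ variables, has a nontrivial common zero. Finite fields have $T_1$, by the theorem of Chevalley and Warning. An extension of transcendence degree $j$ of a $T_i$ field has $T_{i+j}$ \cite{tsen}. (For a finite extension, expand in a basis. For a simple transcendental extension, substitute polynomials of large degree and equate coefficients.)

We also use the Ax--Kochen--Ershov principle (\cite{AK}, \cite{ershov}): two henselian valued fields of residue characteristic zero are elementarily equivalent if their residue fields and their value groups are.

\begin{lemma}\label{ake}
Given an integer $e\geq 0$ and positive degrees $d_1,\dots,d_c$, there is a number $p_0$ with the following property. Let $H$ be a henselian valued field whose residue field $\kappa$ has characteristic $p>p_0$. Suppose that for some $i$, the field $\kappa$ has $T_i$ and the value group $\Gamma$ has rational rank at most $e-i$. Then every system of forms of degrees $d_1,\dots,d_c$ over $H$, in more than $\sum_l d_l^e$ variables, has a nontrivial common zero.
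\end{lemma}

\begin{proof}
By setting variables equal to zero, we may assume that there are exactly $1+\sum_l d_l^e$ of them. The conclusion is then a single sentence $\sigma$ in the language of rings.

Given $H$, consider the fraction field of the group algebra $\kappa[\Gamma]$, valued by the least exponent, and let $H'$ be its henselization. It has residue field $\kappa$ and value group $\Gamma$. Its transcendence degree over $\kappa$ is the rational rank of $\Gamma$. So $H'$ has $T_e$, and $\sigma$ holds in $H'$.

If the lemma failed, there would be counterexamples $H_1,H_2,\dots$ with residue characteristics tending to infinity. For a non-principal ultrafilter, the ultraproducts of the $H_j$ and of the $H_j'$ are henselian of residue characteristic zero. They have the same residue field and the same value group. But $\sigma$ fails in the first and holds in the second, which contradicts the Ax--Kochen--Ershov principle.
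\end{proof}

\subsection{Conics on complete intersections}

\begin{notation}\label{ci}
Let $f_1,\dots,f_c$ be forms over $F$ of degrees $d_1,\dots,d_c\ge2$, in $n\ge c+2$ variables. Assume that their Jacobian matrix has rank $c$ at every nontrivial common zero over $\bar F$. They then define a {\bf smooth complete intersection} $Z\subset\P^{n-1}_F$, which is geometrically integral. Write $\hat Z\subset\A^n\smallsetminus\{0\}$ for the cone over $Z$. The {\bf linking degrees} of $Z$ are the numbers $d_l-|j|$, for $1\le l\le c$ and $|j|<d_l$, listed with multiplicity. Thus $f_l$ contributes $d_l$ once, and each of $1,\dots,d_l-1$ twice.
\end{notation}

\begin{prop}\label{conics}
There is a dense open subset $\Omega\subseteq Z\times Z$ with the following property. Let $H\supseteq F$ be henselian for a nontrivial valuation, and suppose that every system of forms over $H$ in $n$ variables, having the linking degrees of $Z$, has a nontrivial common zero. Then each pair of points in $\Omega(H)$ is linked over $H$.
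\end{prop}

\begin{proof}
For vectors $z,y,z'$ and a scalar $\tau$, define polynomials $G_{l,j}(z,y,z',\tau)$ by
\begin{equation}\label{expand}
f_l\bigl(az+y+(\tau/a)z'\bigr)=\sum_{j=0}^{d_l}G_{l,j}\,a^j+\sum_{j=1}^{d_l}G_{l,-j}\,(\tau/a)^j .
\end{equation}
Here $G_{l,d_l}=f_l(z)$ and $G_{l,-d_l}=f_l(z')$. When $\tau=0$ and $j\ge0$, the polynomials $G_{l,j}$ and $G_{l,-j}$ are the coefficients of $a^j$ in $f_l(az+y)$ and in $f_l(az'+y)$ respectively. So at $\tau=0$, the $G_{l,j}$ with $|j|<d_l$ are forms in $y$ whose degrees are the linking degrees. For $z,z'\in\hat Z$, their vanishing says that the planes spanned by $z,y$ and by $z',y$ lie in the cone over $Z$. Let $J$ be the Jacobian matrix, with respect to $y$, of the polynomials $G_{l,j}$ with $|j|<d_l$.

\medskip

{\it Step 1:} The choice of $\Omega$.

\smallskip

Since $F$ has characteristic zero, there is a dense open subset $Z^\circ\subseteq Z$ such that every line $\ell\subset Z$ meeting $Z^\circ$ is free, meaning that $T_Z|_\ell$ is generated by global sections (\cite{kol96}, II.3.11; \cite{deb}, Proposition~4.14). Let $N$ be the scheme of triples $(z,y,z')$ at which all the $G_{l,j}(z,y,z',0)$ vanish, where $z$ and $z'$ lie over $Z^\circ$, and where $y$ is linearly independent of $z$ and also of $z'$. We claim that the differentials of these equations are independent at each geometric point of $N$.

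Let $\ell$ be the line through $[z]$ and $[y]$. The differential with respect to $z$ of the $G_{l,j}$ with $j\ge1$ is the map on global sections induced by the surjection
$$(df_1,\dots,df_c):\O_\ell^{\,n}\longrightarrow\bigoplus_l\O_\ell(d_l-1).$$
By the Euler sequence, the kernel of this surjection is an extension of $T_Z|_\ell(-1)$ by $\O_\ell(-1)$. Since $\ell$ is free, the kernel has no $H^1$, and so this differential is surjective. Likewise, the $G_{l,j}$ with $j\le-1$ have surjective differential with respect to $z'$. The first group of equations does not involve $z'$, and the second does not involve $z$. The remaining equations $G_{l,0}=f_l(y)$ involve only $y$, and have independent differentials because $Z$ is smooth. This proves the claim, and $N$ is smooth.

By generic smoothness, the critical values of the projection $N\to\hat Z\times\hat Z$ lie in a proper closed subset. This subset may be taken invariant under scaling $z$ and $z'$. Let $\Omega$ be the part of $Z^\circ\times Z^\circ$ obtained by removing its image, the diagonal, and the pairs of points that span a line contained in $Z$. Since $Z$ is not a linear space, $\Omega$ is dense and open.

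At a point of $N$ over $\Omega$, the matrix $J$ has full rank $\sum_l(2d_l-1)$. Indeed, by the claim, the differential of the $G_{l,j}$ with $|j|<d_l$ is surjective on the tangent space of $\hat Z\times\A^n\times\hat Z$. Its kernel is the tangent space of $N$, which maps onto that of $\hat Z\times\hat Z$. So the differential is already surjective on the tangent space of $\A^n$.

\medskip

{\it Step 2:} Constructing the link.

\smallskip

Let $z,z'\in H^n$ represent a point of $\Omega(H)$. By the hypothesis on $H$, there is a nonzero $y_0\in H^n$ with $G_{l,j}(z,y_0,z',0)=0$ for $|j|<d_l$. If $y_0$ were in the span of $z$ and $z'$, the line through $[z]$ and $[z']$ would lie in $Z$. So $z,y_0,z'$ are linearly independent, and $(z,y_0,z')\in N(H)$. By Step~1, $J$ has full rank at $(z,y_0,z',0)$.

Let $M\subset\hat Z\times\A^n\times\hat Z\times\mathbb G_m$ be the locally closed subscheme on which the $G_{l,j}$ with $|j|<d_l$ vanish, $J$ has full rank, and the three vectors are linearly independent. The implicit function theorem holds over henselian fields (\cite{GPR}, Theorem~9.2). For a small nonzero $\tau\in H$, it gives a vector $y$ near $y_0$ such that $m=(z,y,z',\tau)$ lies in $M(H)$.

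By the condition on $J$, the projection $M\to\hat Z\times\hat Z\times\mathbb G_m$ is smooth. By (\ref{expand}) and linear independence, the formula
$$\Psi\bigl((z,y,z',\tau),a\bigr)=[\,a^2z+ay+\tau z'\,]$$
defines a morphism $\Psi:M\times\P^1\to Z$. Its values at $a=0$ and $a=\infty$ are $[z']$ and $[z]$. Hence $\ev:M\to Z\times Z$ is smooth, and the two given points are linked.
\end{proof}

\subsection{Zeros of forms}

For integers $d\ge2$ and $e\ge0$, put
$$N_e(d)=d^e+2\sum_{j=1}^{d-1}j^e .$$
In particular, $N_3(d)=d^3+d^2(d-1)^2/2=d^2(d^2+1)/2$.

\begin{thm}\label{main}
Given $i\ge0$ and $d_1,\dots,d_c\ge2$, there is a number $p_0$ with the following property. Let $K$ be a complete discretely valued field of characteristic zero, whose residue field has characteristic $p>p_0$ and has property $T_i$. Let $F$ be a function field in one variable over $K$. Let $Z\subset\P^{n-1}_F$ be a smooth complete intersection of degrees $d_1,\dots,d_c$, where
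$$n>\sum_{l=1}^cN_{i+2}(d_l).$$
Then $Z(F)$ is Zariski dense in $Z$.

In particular, for $p>p_0(d)$, every nonsingular form of degree $d$ in more than $d^2(d^2+1)/2$ variables over the function field of a curve over a finite extension of $\Q_p$ has a nontrivial zero.
\end{thm}

\begin{proof}
Let $e=i+2$. Take $p_0$ large enough that Lemma~\ref{ake} holds for this $e$, both for the degrees $d_1,\dots,d_c$ and for the linking degrees. The sum of the $e$th powers of the linking degrees is $\sum_lN_e(d_l)$, which is at least $\sum_l d_l^e$. So $n$ is large enough for both lists. Replacing $K$ by its algebraic closure in $F$ preserves the hypotheses, and so we may use Notation~\ref{basic}. By Theorem~\ref{curvepatching}, it remains to check the two local conditions.

For solvability, let $v\in\mathcal V$. Suppose first that $v$ is nontrivial on $K$, and let $j$ be the transcendence degree of its residue field over $k$. That residue field has $T_{i+j}$. By Abhyankar's inequality, the value group has rational rank at most $2-j$. So Lemma~\ref{ake} applies to $F_v$, and $Z(F_v)\ne\varnothing$.

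Suppose instead that $v$ is trivial on $K$. Then $v$ is discrete, with residue field a finite extension $K'$ of $K$. The composite of $v$ with the valuation of $K'$ is a henselian valuation on $F_v$. Its value group has rational rank two, and its residue field is finite over $k$. So Lemma~\ref{ake} applies in this case too.

For linking, let $H$ be an overlap field. Its residue field has $T_i$, and its value group has rational rank $2=e-i$. By Lemma~\ref{ake}, every system over $H$ in $n$ variables with the linking degrees has a nontrivial common zero. The linking condition therefore follows from Proposition~\ref{conics}.

The last assertion is the case $i=c=1$, since finite fields have $T_1$.
\end{proof}

The theorem extends to forms whose singular locus is not too large.

\begin{cor}\label{singular}
Let $F$ be the function field of a curve over a finite extension of $\Q_p$, where $p>p_0(d)$. Let $f$ be a form of degree $d$ over $F$ with no nontrivial zero. Then the common zero locus of the partial derivatives of $f$ has codimension at most $d^2(d^2+1)/2$ in affine space.
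\end{cor}

\begin{proof}
Otherwise a general linear subspace of dimension $N_3(d)+1$ meets that locus only at the origin. By Bertini's theorem, the restriction of $f$ to such a subspace is nonsingular. Since $F$ is infinite, the subspace can be chosen over $F$. This contradicts Theorem~\ref{main}.
\end{proof}

\begin{remark}\label{lower}
The number $d^2(d^2+1)/2$ cannot be replaced by anything smaller than $d^3$, even for nonsingular forms. To see this, let $k$ be finite, and let $\nu$ be the norm form of its extension of degree $d$. The form $\sum_{j<d}x^j\nu(X_j)$, in $d^2$ variables, has no nontrivial zero over $k(x)$. Lift it to a form $f_0$ over $T[x]$, and consider
$$f=\sum_{l<d}t^lf_0(X^{(l)})+t^dg,$$
where the $X^{(l)}$ are disjoint sets of variables and $g$ is a form of degree $d$ over $T$ in all $d^3$ of them. For general $g$, the form $f$ is nonsingular. A nontrivial zero over $K(x)$ could be scaled to be primitive for the Gauss valuation. Reducing modulo $t,t^2,\dots,t^d$ in turn shows that each $X^{(l)}$ is divisible by $t$, a contradiction.

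So for $p>p_0(d)$, the largest number of variables in a nonsingular anisotropic form of degree $d$ over $\Q_p(x)$ lies between $d^3$ and $d^2(d^2+1)/2$. In our proof, the solvability condition already holds with $d^3+1$ variables. The additional variables are needed only for linking.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
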